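\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\Gm{\mathbb G_m}
\def\cP{\mathcal P}
\def\cL{\mathcal L}
\def\cZ{\mathcal Z}
\def\cR{\mathcal R}
\def\FP{\mathcal{FP}}
\def\fM{\mathfrak M}
\def\fN{\mathfrak N}
\def\eps{\epsilon}
\def\Cut{\mathrm{Cut}}
\def\Flow{\mathrm{Flow}}
\def\dlog{\mathrm{dlog}\,}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title[The no-$\pi$ theorem at all loop orders]
{The graph coproduct and motivic periods: the no-$\pi$ theorem
through weight six at all loop orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

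\begin{abstract}
Even zeta values cancel from finite massless two-point functions.
Through five loops this is accounted for by a rule found by computation:
$\zeta(4)$ and $\zeta(6)$ enter the Laurent expansion of a propagator
integral only through fixed deformations of $\zeta(3)$ and $\zeta(5)$.
We prove this rule for the motivic lifts of all propagator integrals, with
any number of loops, in weights up to six. In the same range, convergent
massless Feynman integrals involve no constants other than $1$, $\zeta(3)$,
$\zeta(5)$ and $\zeta(3)^2$. This contains the motivic form of a conjecture
of Panzer and Schnetz. We also prove Brown's small graphs conjecture for
graphs without masses and momenta. The Connes--Kreimer coproduct determines
the poles of a regularized integral, and we show by Hodge theory that in low
weight the poles determine everything else.
\end{abstract}

\maketitle
\tableofcontents

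\section*{Introduction}

The Hopf algebra of Feynman graphs \cite{CK} and Goncharov's Hopf algebra of
iterated integrals \cite{Gon} are instances of one construction.
G\'alvez-Carrillo, Kaufmann and Tonks \cite{GKT} showed that both coproducts
are dual to composition in a Feynman category. This explains why the two
structures look alike. It leaves open how much the first one knows about the
second: to what extent do subgraphs and quotient graphs dictate the periods
that Feynman integrals produce? We answer this question in low weight, for
all massless graphs at once.

The classical test case is the absence of $\pi$. In 1991 it was found that
$\zeta(4)$ occurs in individual diagrams of the Adler function of QCD but
drops out of their sum \cite{GKL}. The same was later seen in many other
quantities, and Jamin and Miravitllas conjectured that it persists to all
orders for a suitable definition of the coupling \cite{JM}. The cancellation
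has been traced to a property of massless propagator integrals, or
p-integrals, in dimension $4-2\eps$. Up to weight six, even zeta values enter
their expansions only through the combinations
\begin{equation*}
\hat\zeta_3=\zeta_3+\tfrac32\eps\,\zeta_4-\tfrac52\eps^3\zeta_6,
\qquad
\hat\zeta_5=\zeta_5+\tfrac52\eps\,\zeta_6 .
\end{equation*}
This \emph{hatted representation} was established at three loops by
Broadhurst \cite{Bh}, at four loops by Baikov and Chetyrkin \cite{BC1}, and
at five loops in \cite{G1,G2}, each time by evaluating master integrals. The
no-$\pi$ theorem of Baikov and Chetyrkin \cite{BC2,BC3} takes it as a
hypothesis. Candidates for the hatted constants are known in much higher
weight \cite{KT,VKKL}, but to our knowledge there has been no proof that they
apply to arbitrary graphs. Direct evaluation cannot supply one, since general
graphs lead far beyond multiple zeta values.

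A parallel question concerns convergent integrals. Brown \cite{Br1} proved
that their motivic lifts of bounded weight span a finite dimensional space,
and he excluded logarithms from it. Panzer and Schnetz \cite{PS} tabulated the
expected dimensions for $\phi^4$ theory. Already the absence of $\zeta(2)$ is
stated as a conjecture in \cite{PS} and again in \cite{Por}.

We settle both questions in weights up to six, with no restriction on the
graph. The results concern motivic periods. This is the setting in which
the coefficient of $\zeta(4)$ in a period is defined without assuming
transcendence conjectures.

The proof is an induction along the graph coproduct. We give every edge its
own regulator. The integral of a graph $G$ then has simple poles, indexed by
the terms $\gamma\otimes G/\gamma$ of the coproduct, and the residues are
products. The part of a minimal counterexample that violates the hatted
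representation therefore has no poles. Such a pole-free part is a compact
twisted cycle in the complement of the graph hypersurface. The main work is
to show that these cycles do not exist in weight at most six, unless the graph
has two edges in series or in parallel. In that case it reduces to a smaller
graph by Euler's beta integral, which is thus the only source of constants in
this range.

Using poles to determine finite parts is the idea of the glue-and-cut method
\cite{BC1}, and bounding the size of the relevant graphs by the weight is the
idea of Brown's small graphs principle \cite{Br1}. Motivic lifts of expansions
in the exponents were studied by Brown and Dupont \cite{BD}. We also use the
incidence variety of a graph hypersurface, cf.\ \cite{Bl}, and the projective
invariance of self-stresses from rigidity theory \cite{CW}.

\subsection*{Organization of the paper and overview of results}
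The results are stated in \S\ref{previewpar}. The rest of \S\ref{generalpar}
constructs the motivic expansions, proves the small graphs principle, and
reduces the hatted representation to a vanishing statement,
Theorem \ref{rigidthm}. That theorem is proved in \S\ref{rigidpar}.
In \S\ref{conseqpar} we return to p-integrals, convergent integrals and
$\beta$-functions. A summary and the remaining questions are in
\S\ref{summarypar}. The appendix lists the facts from Hodge theory that we use.

\subsection*{Notation}
For a connected graph $G$ with vertex set $V$ and edge set $E$ we put
$r=|V|-1$, $h=|E|-r$ and $n=|E|-1$. The rank and the loop number of
$\gamma\subset E$ are $r(\gamma)$ and $h(\gamma)$. A \emph{2-connected} graph
is connected, has at least two edges, and has no self-loops or cut vertices.
A \emph{block} is a 2-connected graph or a single edge. Two edges are
\emph{in series} if they form a cut. For variables $s_e$ we write
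$s^\gamma=\prod_{e\in\gamma}s_e$ and $s(\gamma)=\sum_{e\in\gamma}s_e$.

We work in the category $\mathcal H$ of Betti and de Rham realizations of
\cite{Br2}. Its ring of effective periods is $\cP$. This ring has a
multiplicative Hodge filtration $F$ with $F^0\cP=\cP$, so that each $F^p\cP$
is an ideal, and a weight filtration $W$. A motivic multiple zeta value of
weight $k$ lies in $F^k\cap W_{2k}$. On multiple zeta values, reduction modulo
$F^7$ discards exactly the weights above six. The motivic lift of $\zeta(k)$
is $\zeta_k$, and
\[
\cZ=\Q\oplus\Q\zeta_3\oplus\Q\zeta_5\oplus\Q\zeta_3^2 .
\]

\section{The general case: motivic expansions and the graph coproduct}
\label{generalpar}

\subsection{Preview}\label{previewpar}

\begin{df}
A series with coefficients in $\cP$, in $\eps$ and possibly further variables,
is \emph{hatted} if it is congruent modulo $F^7\cP$ to
\[
f_0+f_3\,\hat\zeta_3+f_5\,\hat\zeta_5+f_6\,\hat\zeta_3^{\,2},
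\]
where the $f_i$ have rational coefficients. Denominators with rational
coefficients are allowed throughout.
\end{df}

Hatted series form a ring. The motivic Laurent expansion of a p-integral is
defined in \S\ref{pintpar}. Its period is the usual expansion.

\begin{thm}\label{mainthm}
Let $\Phi(\eps)$ be a p-integral with $\ell$ loops. Then the motivic Laurent
expansion of $\Gamma(1-\eps)^\ell\,\Phi(\eps)$ is hatted.

In particular, if a polynomial in such expansions with coefficients in
$\Q((\eps))$ has no pole, then its value at $\eps=0$ lies in $\cZ+F^7\cP$.
\end{thm}

Let $\FP\subset\cP$ be Brown's algebra $\FP^{\mathfrak m}_{0,0}$ of motivic
Feynman periods without masses and momenta \cite{Br1}. It is generated by the
periods of the graph motives of 2-connected graphs over the Feynman simplex.
It contains the lifts of all convergent massless vacuum integrals, with any
numerator and in any even dimension.

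\begin{thm}\label{periodthm}
We have $\FP\subset\cZ+F^7\cP$ and $W_{13}\FP\subset\cZ$. In particular none
of $\zeta_2$, $\zeta_4$, $\zeta_6$, $\zeta_2\zeta_3$ is a motivic Feynman period.
\end{thm}

The third result holds in all weights. Let $\cR(G)\subset\cP$ be the span of
the coefficients of the analytically regularized integrals of $G$, defined in
\S\ref{chainpar}.

\begin{thm}\label{smallthm}
Let $G$ be 2-connected. The motivic Feynman periods of $G$ lie in $\cR(G)$.
The space $W_k\cR(G)$ lies in the algebra generated by the $\cR(G')$ for the
2-connected minors $G'$ of $G$ with at most $k$ edges.
\end{thm}

This is \cite[Conjecture 1]{Br1} for graphs of type $(0,0)$. The notion of
regularization, which is left open there, is taken to be analytic
regularization \cite{Sp}.

\subsection{Motivic expansions}

\subsubsection{The twisted motive}
Let $G$ be 2-connected. On the torus $T=\Gm^E/\Gm$ with coordinates $a_e$
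consider $K_G=\sum_\tau a^\tau$, where $\tau$ runs over the spanning trees.
Let $U=U_G\subset T$ be the locus $K_G\neq0$, and let $\sigma\subset U$ be the
set of positive real points. Put
\[
R=\Q[[s_e:e\in E]],\qquad \delta=s(E)/r,\qquad \eps=-\delta,\qquad
t_e=\delta-s_e .
\]
With $\alpha_e=1/a_e$ and the Symanzik polynomial $\Psi_G=\alpha^EK_G$, the
regulating factor is the function of degree zero
\[
u=K_G^{-\delta}\prod_e a_e^{s_e}=\Psi_G^{-\delta}\prod_e\alpha_e^{t_e}.
\]

Let $\mathfrak m$ be the maximal ideal of $R$, and give each $s_e$ the Hodge
type $(-1,-1)$. The trivial bundle with fiber $R/\mathfrak m^k$ and connection
$d+\dlog u$ underlies the logarithm sheaf $\cL_k$. This is a symmetric power
of a Kummer extension, and its graded pieces are sums of copies of $\Q(j)$
with $0\le j<k$. Cohomology with coefficients in $\cL$ means the inverse limit
over $k$. We set
\[
M_G=H^n(U,\cL).
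\]
This is a pro-object of $\mathcal H$. Its elements are always taken in the de
Rham realization. Since $U$ is affine of dimension $n$, we have
$M_G/\mathfrak mM_G=H^n(U)$, and $M_G$ is generated over $R$ by finitely many
regular $n$-forms.

\subsubsection{The regularized chain}\label{chainpar}
Let $X$ be the complement of the closure of $\{K_G=0\}$ in the permutohedral
compactification of $T$, and let $\jmath:U\to X$ be the inclusion. The
boundary $B=X\setminus U$ has components $B_\gamma$ for
$\varnothing\ne\gamma\subsetneq E$. One reaches $B_\gamma$ by sending the
$a_e$ with $e\in\gamma$ to infinity at a common rate. The leading term of
$K_G$ along $B_\gamma$ is $K_\gamma K_{G/\gamma}$, and the closure of $\sigma$
in $X$ is a compact manifold with corners \cite{BEK,Br1}. The exponent of $u$
along $B_\gamma$ is
\[
\lambda_\gamma=r(\gamma)\delta-s(\gamma)=t(\gamma)-h(\gamma)\delta .
\]
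These linear forms are pairwise non-proportional. Indeed, the coefficients of
$\lambda_\gamma$ take two values and so determine the partition
$\{\gamma,E\setminus\gamma\}$. Moreover
$\lambda_\gamma+\lambda_{E\setminus\gamma}$ is a non-zero multiple of $\delta$,
because $G$ is 2-connected. Put $\Lambda=\prod_\gamma\lambda_\gamma$.

We regularize $\sigma$ in the standard way \cite{KY}. The collar along each
$B_\gamma$ is replaced by a small circle around $B_\gamma$ with coefficient
$(e^{2\pi i\lambda_\gamma}-1)^{-1}$, and products are taken at the corners.
The result is a compact twisted cycle. It defines a linear functional on the
Betti realization of $M_G$ with denominator $\Lambda$. Composing it with the
universal comparison isomorphism gives an $R$-linear map
$x\mapsto I_G(x)$ on $M_G$, such that $\Lambda I_G(x)$ is a power series in
the $s_e$ whose coefficients are motivic periods. If $x$ is the class of a
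form $\omega$, the period of $I_G(x)$ is the germ at $s=0$ of the meromorphic
continuation of $\int_\sigma u\,\omega$.

We let $\cR(G)$ be the span of the coefficients of all $\Lambda I_G(x)$. For a
single edge, $U$ is a point and the integral is $1$.

\begin{prop}\label{basicprop}\mbox{}
\begin{enumerate}
\item[(i)] The coefficients of $I_G(x)$ lie in $\cP$. If $x\in F^pM_G$, then
the homogeneous part of degree $j\in\mathbb Z$ has coefficients in $F^{p+j}\cP$.
\item[(ii)] The poles of $I_G(x)$ are simple. If $\gamma$ and $G/\gamma$ are
blocks, the residue along $\lambda_\gamma=0$ is an $R$-linear combination of
products $I_\gamma(x')I_{G/\gamma}(x'')$, with the same $\delta$ in both
factors. Otherwise the residue is zero.
\item[(iii)] Every motivic Feynman period of $G$ is the constant term of some
$I_G(x)$ that has no poles.
\item[(iv)] $I_G$ commutes with those automorphisms of $G$ that permute the
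edges evenly.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $M_!=H^n(X,\jmath_!\cL)$. On classes that come from $M_!$, the
regularized chain gives the same functional as the relative cycle $\sigma$.
For such a class $I_G(x)$ is a power series. A coefficient of degree $j$ is a
period of the effective object $H^n(X,\jmath_!\cL_{j+1})(-j)$ with de Rham
class $x$. This proves the claim for $M_!$. The stalks of $R\jmath_*\cL_k$
along $B_\gamma$ are killed by $e^{2\pi i\lambda_\gamma}-1$. Hence a power
$\Lambda^m$ kills the cokernel of $M_!\to M_G$. If $x\in F^pM_G$, then
$\Lambda^mx$ lifts to $F^{p-m\deg\Lambda}M_!$ by (A1), and the claim follows
for $x$.

(ii) The coefficient of $(e^{2\pi i\lambda_\gamma}-1)^{-1}$ in the regularized
chain is the tube over the regularized face $\bar\sigma\cap B_\gamma$. The
tube map is adjoint to the Poincar\'e residue, which is a morphism in
$\mathcal H$. So the residue of $I_G(x)$ is the regularized integral of the
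Poincar\'e residue of $x$ over this face. If $\gamma$ and $G/\gamma$ are blocks,
the open stratum of $B_\gamma$ is $U_\gamma\times U_{G/\gamma}$, and we apply
the K\"unneth formula. Otherwise, rescaling one block of $\gamma$ or of
$G/\gamma$ gives a $\Gm$-action on the open stratum. The exponent of $u$ along
the orbits is $\pm\lambda_{\gamma'}$ for some $\gamma'\neq\gamma$, which is
non-zero modulo $\lambda_\gamma$. The twisted cohomology of the stratum is then
a torsion module, and the integral vanishes.

(iii) The graph motive is $H^n(X,B)$, since further toric blow-ups of the
model of \cite{BEK,Br1} do not change relative cohomology. The functions
$a^\tau/K_G$ define a proper map from $X$ onto an affine variety $X'$ of
dimension $n$. It identifies $U$ with the open set where all coordinates are
non-zero, and it maps $B$ onto the complement. Hence
$H^{n+1}(X,\jmath_!\mathcal F)=0$ for every local system $\mathcal F$ on $U$.
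It follows that $M_!\to H^n(X,B)$ is surjective.

(iv) These automorphisms preserve the oriented chain $\sigma$.
\end{proof}

\begin{rmk}
The pairs $(\gamma,G/\gamma)$ in (ii) are the factorizations of $G$ in the
Feynman category of graphs. Thus the residues of $I_G$ are the terms of the
coproduct of \cite{GKT}, evaluated by $I\otimes I$.
\end{rmk}

\subsection{The small graphs principle}

\begin{proof}[Proof of Theorem \ref{smallthm}]
The first claim is Proposition \ref{basicprop}(iii). For the second, extend
scalars to $\C$ and use Deligne's splitting of the weight filtration. It makes
$\cP$ a non-negatively graded algebra. The map $I_G$ is homogeneous, with
$s_e$ of weight $-2$, so $\cR(G)$ is a graded subspace.

We use induction on $|E|$ and may assume $|E|>k$. Let $j\le k$, and let $\psi$
be a functional on the part of weight $j$ of $\cP$ that kills the algebra in
the statement. By Proposition \ref{basicprop}(ii) and the induction hypothesis,
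$\psi$ kills all residues of $I_G(x)$. So $\psi I_G(x)$ is a power series. If
$x$ has weight $w$, this series is homogeneous of degree $(j-w)/2$.

Now $U$ is the complement of a non-empty hypersurface in $\PP^n$, so the
weights of $H^n(U)$ are at least $n+1=|E|>k$. Hence $M_G$ is generated by
elements of weight $w>j$, and $\psi I_G=0$.
\end{proof}

\subsection{The hatted representation for arbitrary exponents}

\subsubsection{Normalization}
We lift the gamma function by
$\Gamma(1+x)=\exp\sum_{k\ge2}\zeta_k(-x)^k/k$. Euler's constant cancels from
all the ratios below. Set
\[
N_G=\frac{\prod_e\Gamma(1+s_e)}{\Gamma(1+\delta)^r},\qquad
N_G^*=\frac{\prod_e\Gamma(1+t_e)}{\Gamma(1+\delta)^h}.
\]
Both are $1$ for a single edge, and $N_G=N_\gamma N_{G/\gamma}$ on
$\lambda_\gamma=0$.

\begin{thm}\label{hatthm}
For every 2-connected graph $G$ and every $x\in M_G$, the series $I_G(x)/N_G$
and $I_G(x)/N_G^*$ are hatted.
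\end{thm}

The two assertions are equivalent by the next lemma, which also shows where
$\hat\zeta_3$ and $\hat\zeta_5$ come from.

\begin{lem}\label{normlem}
$N_G/N_G^*$ and its inverse are hatted.
\end{lem}

\begin{proof}
Since $\sum_e(s_e-t_e)=(r-h)\delta$, we have
\[
\log\frac{N_G}{N_G^*}=\sum_e\sum_{k\ge2}\frac{(-1)^k\zeta_k}{k}
\bigl(s_e^k-t_e^k-(s_e-t_e)\delta^{k-1}\bigr).
\]
Write $q=s_et_e$ and use $s_e+t_e=\delta$. For $k=2,\dots,6$ the bracket is
$(s_e-t_e)q$ times $0$, $-1$, $-2\delta$, $q-3\delta^2$ and
$3\delta q-4\delta^3$ respectively. Modulo $F^7$ this gives
\[
\log\frac{N_G}{N_G^*}\equiv\sum_e(s_e-t_e)s_et_e
\Bigl(\tfrac13\hat\zeta_3+\tfrac15(3\delta^2-s_et_e)\hat\zeta_5\Bigr).\qedhere
\]
\end{proof}

\subsubsection{Series and parallel edges}

\begin{lem}\label{splem}
Theorem \ref{hatthm} holds if $|E|=2$. If $|E|\ge3$ and two edges of $G$ are
parallel or in series, then it follows from the case of the graph $G_0$ in
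which they are merged into one edge.
\end{lem}

\begin{proof}
For $|E|=2$ we have $U=\PP^1\setminus\{0,1,\infty\}$, and $M_G$ has rank one.
The integral of $\dlog(y/(1-y))$ against $y^{s'}(1-y)^{s''}$ is
\[
\Bigl(\frac1{s'}+\frac1{s''}\Bigr)\mathsf B(s',s''),\qquad
\mathsf B(s',s'')=\frac{\Gamma(1+s')\Gamma(1+s'')}{\Gamma(1+s'+s'')}.
\]
This identity holds motivically, cf.\ \cite[\S1.2]{BD}. Indeed, as the rank is
one, the coefficients of degree $k$ in the logarithm of the lift of $\mathsf B$
are primitive. They are real periods of weight $k$ of mixed Tate motives over
$\mathbb Z$. So they are rational multiples of $\zeta_k$, and their periods
determine them. Since $N_G=\mathsf B$, the first claim follows.

Let $e',e''$ be parallel. The open subset $a_{e'}+a_{e''}\ne0$ of $U_G$
contains $\sigma$ and is isomorphic to
$U_{G_0}\times(\PP^1\setminus\{0,1,\infty\})$. The chain $\sigma$ and the
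factor $u$ are products, where the merged edge has exponent $s_{e'}+s_{e''}$.
By restriction and the K\"unneth formula, $I_G(x)$ is a linear combination,
over the fraction field of $R$, of series
$I_{G_0}(x_0)\mathsf B(s_{e'},s_{e''})$. Also
$N_G=N_{G_0}\mathsf B(s_{e'},s_{e''})$.

For edges in series, argue in the same way with $\alpha,t,N^*$ in place of
$a,s,N$, and apply Lemma \ref{normlem}.
\end{proof}

\subsubsection{The induction}
The remaining graphs are handled by the following theorem.

\begin{thm}\label{rigidthm}
Let $G$ be 2-connected with no two edges parallel or in series. Let
$\varphi:M_G\to R$ be $R$-linear, and suppose that for each $p$ it maps
$F^pM_G$ to polynomials of degree at most $6-p$. If $G$ is the complete graph
$K_4$, suppose also that $\varphi$ commutes with the automorphisms of $G$.
Then $\varphi=0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{hatthm}]
We use induction on $|E|$. By Lemma \ref{splem} we may assume that $G$ is as
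in Theorem \ref{rigidthm}. Choose a basis of $\cP/F^7\cP$ that is adapted to
$F$ and contains $1,\zeta_3,\zeta_4,\zeta_5,\zeta_3^2,\zeta_6$. Let $[b]$
denote the coefficient of a basis element $b$. A series is hatted if and only
if it is killed by
\[
[\zeta_4]-\tfrac32\eps[\zeta_3],\qquad
[\zeta_6]-\tfrac52\eps[\zeta_5]+\tfrac52\eps^3[\zeta_3],
\]
and by $[b]$ for every $b$ other than these six elements. Let $\psi$ be one of
these operators. It maps $F^p\cP$ to polynomials in $\eps$ of degree at most
$6-p$.

Put $\varphi(x)=\psi(I_G(x)/N_G)$. By Proposition \ref{basicprop}(ii) and the
induction hypothesis, all residues of $I_G(x)/N_G$ are hatted. So $\varphi$
takes values in $R$. The coefficients of degree $j$ of $N_G^{-1}$ lie in
$F^j\cP$, so Proposition \ref{basicprop}(i) gives the degree bound. Every
automorphism of $K_4$ permutes the edges evenly, so
Proposition \ref{basicprop}(iv) gives the equivariance. Hence $\varphi=0$.
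\end{proof}

\section{Functionals without poles}\label{rigidpar}

This section proves Theorem \ref{rigidthm}. The graph $G$ is simple and all
its vertices have degree at least three. So either $G=K_4$, or $r\ge4$ and
$n\ge7$.

Suppose that $\varphi\ne0$. After dividing by a power of $\delta$, we may
assume that $\varphi$ is non-zero modulo $\delta$. This preserves the
hypotheses. \emph{For the rest of this section we set $\delta=0$ and extend
scalars to $\C$.} Thus $R$ now denotes $\C[[s_e]]/(s(E))$, and $\cL$ is defined
on all of $T$. Let $\cL'$ be obtained from $\cL$ by $s\mapsto-s$.

\subsection{Reduction to the graph hypersurface}
Orient the edges. Let $\Cut\subset\C^E$ be the space of potential differences,
of dimension $r$. Let $\Flow\subset\C^E$ be its orthogonal complement, of
dimension $h$. The determinant of the quadratic form $\sum a_ey_e^2$ on $\Cut$
is $K_G$. Let $Z_k\subset T$ be the locus where this form has corank at least
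$k$, so that $Z_1=T\setminus U$. The incidence variety is
\[
\tilde Z=\{(a,y)\in T\times\PP(\Cut):(a_ey_e)_e\in\Flow\}\longrightarrow Z_1 .
\]

Poincar\'e duality and (A4) give
$\mathrm{Hom}_R(H^n(U,\cL),R)=H^n_c(U,\cL')(n)$. The degree bound says that
$\varphi$ lies in $F^{-6}$ of this group. The groups $H^j_c(T,\cL')$ are
computed by a Koszul complex and vanish for $j<2n$. So we may regard
$\varphi$ as a non-zero class
\[
\varphi\in F^{n-6}H^{n-1}_c(Z_1,\cL').
\]
Let $\tilde\varphi$ be its pull-back to $\tilde Z$. We show in \S\ref{deeppar}
that $\tilde\varphi\ne0$, and in \S\S\ref{incidencepar}--\ref{tetrapar} that
$\tilde\varphi=0$.

\begin{lem}\label{decomplem}
The $R$-module $H^{n-1}_c(\tilde Z,\cL')$ is torsion-free. The kernel of
$H^{n-1}_c(Z_1,\cL')\to H^{n-1}_c(\tilde Z,\cL')$ has a finite filtration
whose graded pieces are subquotients of
\begin{equation}\label{deepeq}
H_c^{n-2-2i}(Z_{i+1},\cL')(-i),\qquad i\ge2 .
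\end{equation}
\end{lem}

\begin{proof}
Let $\Delta_k$ be the locus of corank at least $k$ in the projective space of
all quadratic forms on $\Cut$. Let $\pi:\tilde\Delta\to\Delta_1$ be the
corresponding incidence variety, which is smooth. Over a form of corank $k$
the fiber is $\PP^{k-1}$, and these forms have codimension
$\binom{k+1}2-1\ge2(k-1)$ in $\Delta_1$, with equality only for $k=1,2$. So
$\pi$ is semismall, and the decomposition theorem \cite{BBD,Sa} gives
\[
R\pi_*\Q=\mathcal I_1\oplus\mathcal I_2(-1)[-2].
\]
Here $\mathcal I_k$ is the intersection complex of $\Delta_k$, normalized to
begin in degree zero. On the other hand
$R^{2i}\pi_*\Q=\Q_{\Delta_{i+1}}(-i)$, and the odd direct images vanish.

The sheaf $\mathcal H^0\mathcal I_2$ is non-zero at every point of $\Delta_2$,
so it accounts for all of $R^2\pi_*\Q$. Hence the cone of
$\Q_{\Delta_1}\to\mathcal I_1$ has cohomology only in degrees $2i\ge4$, where
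it is a direct summand of $\Q_{\Delta_{i+1}}(-i)$. Restricting to $T$ and
tensoring with $\cL'$ proves the second claim.

Since $G$ is simple, $T$ is a smooth locally closed subvariety of the space of
quadratic forms. The complex $R\pi_*\Q[\dim\tilde\Delta]$ is perverse, so
$(R\pi_*\Q)|_T[n-1]$ lies in ${}^pD^{\ge0}$. By Artin's vanishing theorem on
the affine variety $T$, we get $H^j_c(\tilde Z)=0$ for $j<n-1$. By (A4), the
module $H_c^{n-1}(\tilde Z,\cL')$ embeds in a free module.
\end{proof}

\subsection{Corank at least three}\label{deeppar}
Say that a variety $Z$ has \emph{defect at least $d$} if
$F^{j-d+1}H^j_c(Z)=0$ for all $j$. This property passes from the strata of a
stratification to the whole variety. It implies the same vanishing with
coefficients in $\cL'$.

\begin{lem}\label{deeplem}
$F^{n-6}$ vanishes on each of the groups \eqref{deepeq}. Hence
$\tilde\varphi\ne0$.
\end{lem}

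\begin{proof}
For a given $i$ it suffices that $Z_{i+1}$ have defect at least $5-i$.

\emph{Step 1: a fibration.} Let $A=A(a)$ be the weighted Laplacian of $G$. It
is a symmetric $V\times V$ matrix with zero row sums. If $a$ has corank $k$,
then $\dim\ker A=k+1$. Invertible diagonal matrices $\theta$ act on symmetric
matrices by $A\mapsto\theta A\theta$. We send $a$ to the orbit of $A(a)$. On
finitely many locally closed pieces this is a morphism of varieties, since an
orbit has a unique representative in which suitable non-zero entries equal $1$.

The matrix $\theta A\theta$ is again a Laplacian exactly when the diagonal of
$\theta$ lies in $\ker A$. It is proportional to $A$ only for scalar $\theta$,
unless $G$ is bipartite and the diagonal of $A$ is zero. Outside this
exceptional case, the fiber through $a$ is therefore the complement of the
coordinate hyperplanes in $\PP(\ker A)$. It has dimension $k$.

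In the exceptional case, $\ker A=H_1\oplus H_2$ with $H_i\neq0$ supported on
the side $V_i$ of the bipartition, and $\theta$ may be rescaled on each side.
The fiber is the product of the complements of the coordinate hyperplanes in
$\PP(H_1)$ and $\PP(H_2)$. It has dimension $k-1$.

By (A3), $Z_4$ and all deeper $Z_k$ have defect at least $3$. This settles
$i\ge3$. It also settles $i=2$, except on the closed subset $Z^0\subset Z_3$
where $G$ is bipartite and the diagonal of $A$ vanishes. It remains to prove
\begin{equation}\label{bipeq}
F^{n-8}H_c^{n-6}(Z^0,\cL')=0 .
\end{equation}
Again, defect at least $3$ suffices.

\emph{Step 2: bipartite graphs.} View $a$ as a $V_1\times V_2$ matrix with
support $E$, where $3\le|V_1|\le|V_2|$. Then $H_1$ and $H_2$ are its two
kernels, and
\[
\dim H_2-\dim H_1=|V_2|-|V_1| .
\]
The matrices with zero row and column sums form a hyperplane arrangement
complement $C\supset Z^0$ of dimension $h-1=n-|V|+1\ge3$. There are five cases.

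(a) If $|V|\ge10$, then $\dim Z^0\le n-9$, and \eqref{bipeq} follows from (A2).

(b) If $|V_2|-|V_1|\ge2$, then $\dim\ker A\ge4$ on all of $C$. So $Z^0=C$,
which has defect at least $3$.

(c) If $|V_2|-|V_1|=1$, then $\dim\ker A$ is odd. So $Z^0\subset Z_4$, and the
fibers in Step 1 have dimension at least $3$.

(d) If $|V_1|=|V_2|=3$, then $G=K_{3,3}$ and $n=8$. The variety $Z^0$ consists
of the matrices of rank one and is $(\PP^1\setminus\{0,1,\infty\})^2$. The
group $H^2_c(Z^0)$ has type $(0,0)$, so $F^0H^2_c(Z^0,\cL')$ injects into it.
A class in the image lifts modulo $\mathfrak m^2$, so it is killed by cup
product with all $\dlog(a_e/a_f)$. These forms generate the ring $H^*(Z^0)$.
By Poincar\'e duality the class is zero.

(e) Let $|V_1|=|V_2|=4$. We may assume $Z^0\ne C$, so $\dim Z^0\le d$ for
$d=n-8\ge3$. By (A2) it suffices to show that the components of $Z^0$ are
unirational, since a smooth projective model of dimension $d$ then has
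$H^2(\Omega^d)=H^{d-2}(\mathcal O)^\vee=0$.

A point of $C$ lies in $Z^0$ when its columns lie in a plane
$\Pi=\{x\in\C^4:\sum x_i=\sum y_ix_i=0\}$, for some non-constant $y$. Each
column has at most one prescribed zero. So the $j$-th column ranges over a
subspace $\Pi_j$, which is $\Pi$ or its intersection with a coordinate
hyperplane. The matrices attached to $y$ form an open subset of the kernel of
$\bigoplus_j\Pi_j\to\Pi$. The dimension of this kernel depends only on the
matroid of $\Pi$, and hence only on which of the $y_i$ coincide. Thus $Z^0$ is
a finite union of images of open subsets of vector bundles over rational
varieties.
\end{proof}

\subsection{The incidence variety}\label{incidencepar}
We now translate $\tilde\varphi$ into linear algebra.

\begin{df}
Let $\fN$ be a matroid of rank $\rho$ on a non-empty set $E'$, with variables
$s_e$ subject to $s(E')=0$. A \emph{solution} for $\fN$ is an alternating
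function $f$ on $\rho$-tuples from $E'$, with values in rational functions of
$s$, that vanishes on non-bases and satisfies
\begin{equation}\label{soleq}
\sum_{i=0}^{\rho}(-1)^if(e_0,\dots,\hat e_i,\dots,e_\rho)=0,\qquad
\sum_{e\in E'}s_e\,f(e,e_2,\dots,e_\rho)=0 .
\end{equation}
\end{df}

Let $\fM$ be the cycle matroid of $G$. Its bases are the spanning trees, and
the bases of its dual $\fM^*$ are their complements. The degree of a rational
function is the degree of its numerator minus that of its denominator.

\begin{lem}\label{clem}
If $\tilde\varphi\ne0$, there is a non-zero function $c(\tau,\kappa)$ with the
following properties.
\begin{enumerate}
\item[(i)] It is a solution for $\fM$ in $\tau$ and for $\fM^*$ in $\kappa$.
\item[(ii)] Its values have degree at most $6-n$.
\item[(iii)] $s^{\tau\cap\kappa}c(\tau,\kappa)$ is a polynomial.
\item[(iv)] For $G=K_4$ it commutes with the automorphisms of $G$.
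\end{enumerate}
\end{lem}

\begin{proof}
Stratify $\tilde Z$ by the sets $O_\gamma$ on which $y_e$ vanishes exactly for
$e\in\gamma$. For $e\in\gamma$ the coordinate $a_e$ is unconstrained on
$O_\gamma$, so $s_e$ kills $H^*_c(O_\gamma,\cL')$. Setting $p_e=a_ey_e$
identifies the open stratum $O=O_\varnothing$ with the complement of the
coordinate hyperplanes in $\PP(\Cut)\times\PP(\Flow)$. It has dimension $n-1$,
and $u=\prod(p_e/y_e)^{s_e}$ on it.

Let $\omega_\tau$ and $\omega^*_\kappa$ be the contractions of
$\bigwedge_{e\in\tau}\dlog y_e$ and $\bigwedge_{e\in\kappa}\dlog p_e$ with the
Euler vector fields. The classes $\omega_\tau\wedge\omega^*_\kappa$ lie in
$F^{n-1}H^{n-1}(O,\cL)$. By (A3) and Nakayama's lemma they generate
$H^{n-1}(O,\cL)$. In each argument they satisfy \eqref{soleq}: the first
relation holds between the forms themselves, and the left side of the second
is exact for the twisted differential.

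For large $m$, the class $(s^E)^m\tilde\varphi$ comes from
$F^{n-6-m|E|}H^{n-1}_c(O,\cL')$, and the preimage is unique up to torsion.
Pair a preimage with $\omega_\tau\wedge\omega^*_\kappa$. The result lies in
$F^{n-6-m|E|}R$, so it is a polynomial of degree at most $6-n+m|E|$. Let
$c(\tau,\kappa)$ be this polynomial divided by $(s^E)^m$. Then (i), (ii) and
(iv) hold. The pairing is perfect over the fraction field, and $\tilde\varphi$
is not torsion by Lemma \ref{decomplem}. So $c\ne0$.

For (iii), localize at the prime $(s_e)$. Only $O$ and $O_{\{e\}}$ then
contribute to the cohomology, so $\tilde\varphi$ comes from their union $O'$.
This union is smooth. It is obtained from an open subset of
$\PP(\Cut)\times\PP(\Flow)$ by blowing up $y_e=p_e=0$ and removing the strict
transforms of $y_e=0$ and $p_e=0$. The volume form vanishes to first order on
the exceptional divisor. So $\omega_\tau\wedge\omega_\kappa^*$ is regular on
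$O'$ unless $e\in\tau\cap\kappa$, and then $c(\tau,\kappa)$ has no pole along
$s_e=0$. In every case $s_e$ times the class extends to $O'$, because $s_e$
kills the cohomology of $O_{\{e\}}$. So the pole is at most simple.
\end{proof}

\subsection{Graphs with at least five vertices}

\begin{lem}\label{matroidlem}
Let $f\neq0$ be a solution for a binary matroid $\fN$ of rank $\rho$.
\begin{enumerate}
\item[(a)] $\fN$ has no loops. In particular $\rho\ge1$.
\item[(b)] If $\rho\ge2$, then the values of $f$ are not all constant.
\item[(c)] If $\rho=2$, then $\fN$ has three parallel classes $A_1,A_2,A_3$.
There is a rational function $q$ with $f(e,e')=\pm s(A_k)\,q$ whenever
$e\in A_i$, $e'\in A_j$ and $\{i,j,k\}=\{1,2,3\}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), take $e_0$ to be a loop in the first relation. For (b), the variable
$s_{e_2}$ does not occur in the second relation, and the other variables are
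linearly independent. For (c), the first relation shows that $f$ depends only
on parallel classes. A binary matroid of rank two has two or three of them.
The second relation forces $f=0$ if there are two, and gives the formula if
there are three.
\end{proof}

\begin{prop}\label{largeprop}
If $G\ne K_4$, there is no non-zero function $c$ as in Lemma \ref{clem}.
\end{prop}

\begin{proof}
For an independent set $\gamma$ of $\fM$, let $c_\gamma$ be the restriction of
$s^\gamma c$ to the subspace on which $s_e=0$ for all $e\in\gamma$. By
Lemma \ref{clem}(iii), $c_\gamma(\tau,\kappa)$ vanishes unless
$\gamma\subset\tau\cap\kappa$. As a function of $\tau\setminus\gamma$ and
$\kappa\setminus\gamma$ it is therefore a solution for $\fM/\gamma$ and for
$\fM^*/\gamma$. These matroids have ranks $\rho=r-|\gamma|$ and
$\rho^*=h-|\gamma|$.

Choose $\gamma$ maximal with $c_\gamma\ne0$. Then $c_\gamma$ has no poles. Its
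values are polynomials, and
\begin{equation}\label{degeq}
\deg c_\gamma\le6-n+|\gamma|=7-r-\rho^* .
\end{equation}
By Lemma \ref{matroidlem}(a), both ranks are positive.

\emph{Case 1: $\rho,\rho^*\ge2$.} Recall that $r\ge4$. If $\rho^*\ge3$, then
$c_\gamma$ is constant, which contradicts Lemma \ref{matroidlem}(b). If
$\rho^*=2$, then Lemma \ref{matroidlem}(c) shows that the values of $c_\gamma$
are $\pm s(A_k)\,q(\tau)$. The three forms $s(A_k)$ have no common factor, so
$q(\tau)$ is a polynomial. It is constant by \eqref{degeq}. But $q$ is a
solution for $\fM/\gamma$, which again contradicts Lemma \ref{matroidlem}(b).

\emph{Case 2: one of the ranks is $1$.} Let $\fN$ be the corresponding matroid
$\fM$ or $\fM^*$, and fix the other argument of $c_\gamma$. Put
$E'=E\setminus\gamma$ and choose $g_0\in E'$. Represent $\fN$ over
$\mathbb F_2$ with basis $\gamma\cup\{g_0\}$. Since $\fN/\gamma$ has no loops,
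each $g\in E'$ has the form $g_0+\sum_{e\in\gamma}x_e(g)\,e$. The values of
$x_e$ partition $E'$ into two sets $A_e$ and $A_e'$.

As $G$ has no edges in series or in parallel, every non-zero linear functional
is non-zero on at least three elements of $\fN$. Hence $A_e$ and $A_e'$ have
at least two elements each, and different $e$ give different partitions.
Modulo $s(E')$, the forms $s(A'_e)$ are therefore pairwise non-proportional,
and none of them is proportional to a single variable.

Fix $e\in\gamma$ and put $\gamma'=\gamma\setminus\{e\}$. The matroid
$\fN/\gamma'$ has rank two and parallel classes $\{e\},A_e,A_e'$. For
$g\in A_e$ and $g'\in A_e'$, Lemma \ref{matroidlem}(c) gives
\[
s_e\,c_{\gamma'}(e,g)=\pm s(A_e')\,c_{\gamma'}(g,g').
\]
The denominator of $c_{\gamma'}(g,g')$ is a monomial that does not involve
$s_e$. Setting $s_e=0$ shows that $s(A_e')$ divides $c_\gamma(g)$, and in rank
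one this value is independent of $g$. This holds for every $e\in\gamma$, so
$\deg c_\gamma\ge|\gamma|$. Then \eqref{degeq} gives $n\le6$, whereas $n\ge7$.
\end{proof}

\subsection{The tetrahedron}\label{tetrapar}

\begin{prop}\label{tetraprop}
For $G=K_4$ there is no non-zero function $c$ as in Lemma \ref{clem}.
\end{prop}

\begin{proof}
Fix an order on $E$. For ordered spanning trees $\tau,\tau'$ put
$\la\tau,\tau'\ra=s^\kappa c(\tau,\kappa)$. Here $\kappa=E\setminus\tau'$ is
ordered so that $(\tau',\kappa)$ is an even permutation of $E$. Passing to
complements and multiplying by $s^\kappa$ interchanges the two relations
\eqref{soleq}. So the pairing is a solution for $\fM$ in both arguments.

Since $n=5$, the value $\la\tau,\tau'\ra$ is a polynomial of degree at most
$4$. It is divisible by $s_e$ for each $e\notin\tau\cup\tau'$. The pairing is
equivariant, because automorphisms permute the edges evenly. Its symmetric and
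antisymmetric parts have the same properties, so we treat them separately.

Label the vertices $1,\dots,4$ and write $z_{ij}=z_i-z_j$. We represent a tree
$\tau$ by the rational function
$\bigwedge_{e\in\tau}\dlog z_e/(dz_{14}\wedge dz_{24}\wedge dz_{34})$. The sign
by which a permutation acts on the volume form cancels between the two
arguments. For $\{i,j,k\}=\{1,2,3\}$ put
\[
S=\frac1{z_{14}z_{24}z_{34}},\quad P_{ij}=\frac1{z_{ij}z_{j4}z_{k4}},\quad
S'=\frac1{z_{12}z_{23}z_{24}},\quad v=s_{14}+s_{24}+s_{34}.
\]
The first relation in \eqref{soleq} gives the partial fraction identities
\[
P_{ij}+P_{ji}=S,\qquad \frac1{z_{12}z_{23}z_{34}}=S'+P_{12},\qquad
\frac1{z_{12}z_{23}z_{14}}=S'+P_{32}.
\]
The second one then gives
\begin{align}
s_{ij}P_{ij}+s_{ik}P_{ik}+s_{i4}S&=0,\label{relone}\\
vS'+s_{14}P_{32}+s_{34}P_{12}&=0.\label{reltwo}
\end{align}
By these relations and their relabelings, $S$ and $P_{12}$ span all trees over
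the field of rational functions in $s$.

\emph{The symmetric part.} By the divisibility property we can write
\[
\la S,S\ra=b\,s_{12}s_{13}s_{23},\qquad
\la P_{ij},P_{ij}\ra=b_{ij}\,s_{ik}s_{jk}s_{i4},
\]
with $b$ and $b_{ij}$ of degree at most one. From $P_{21}=S-P_{12}$ we get
\begin{equation}\label{polareq}
2\la S,P_{12}\ra=\la S,S\ra+\la P_{12},P_{12}\ra-\la P_{21},P_{21}\ra .
\end{equation}
Pair the relation $-s_{13}P_{13}=s_{12}P_{12}+s_{14}S$ with itself, use
\eqref{polareq}, and divide by $s_{12}s_{13}s_{23}s_{14}$. The result is
\begin{equation}\label{keyeq}
s_{13}b_{13}+s_{24}b_{21}=(s_{12}+s_{14})(b_{12}+b).
\end{equation}
Hence $b_{13}$ lies in the ideal $(s_{24},\,s_{12}+s_{14})$. The relabeling
$(12)(34)$ preserves the path $P_{13}$, so the same computation puts $b_{13}$
in the ideal $(s_{13},\,s_{12}+s_{23})$. These four linear forms are
independent modulo $s(E)$, and $b_{13}$ has degree at most one. So $b_{13}=0$.
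Likewise all $b_{ij}$ vanish, and $b=0$ by \eqref{keyeq}. By \eqref{polareq}
the pairing vanishes on $S$ and $P_{12}$, so it is zero.

\emph{The antisymmetric part.} Write $\la S,P_{12}\ra=q\,s_{13}s_{23}$, with
$q$ of degree at most two. We have $\la S,P_{21}\ra=-\la S,P_{12}\ra$, and
\eqref{relone} gives $s_{13}\la S,P_{13}\ra=-s_{12}\la S,P_{12}\ra$. By
equivariance, $q$ is alternating under the permutations of $\{1,2,3\}$.
Pairing \eqref{reltwo} with $S$ now gives
\[
v\,\la S,S'\ra=q\,s_{13}(s_{12}s_{14}-s_{23}s_{34}).
\]
So $v$ divides $q$, and $q/v$ is alternating of degree at most one. The
permutation representation on the six edges does not contain the sign
character of the symmetric group on $\{1,2,3\}$. Hence $q=0$, and the pairing
is zero.
\end{proof}

Lemma \ref{clem} and Propositions \ref{largeprop} and \ref{tetraprop} show that
$\tilde\varphi=0$, which contradicts Lemma \ref{deeplem}. This proves
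Theorem \ref{rigidthm}, and with it Theorem \ref{hatthm}.

\section{Consequences and examples}\label{conseqpar}

\subsection{Propagator integrals}\label{pintpar}
A \emph{scalar p-integral} is the massless Euclidean Feynman integral of a
graph with one external momentum $p$, evaluated at $p^2=1$. We use the measure
$d^Dk/\pi^{D/2}$ for each of its $\ell$ loops. We allow any dimension
$D\in2\mathbb Z-2\eps$ and any positive integer powers $\nu_e$ of the
propagators. A \emph{p-integral} is a $\Q(\eps)$-linear combination of scalar
p-integrals with the same number of loops. This includes all integrals with
tensor numerators in dimension $4-2\eps$ \cite{Ta}.

Join the two external vertices by a new edge $0$, and call the result $G$.
Then $h=\ell+1$. We may assume that $G$ is 2-connected, since any further block
would be scaleless. Define $\nu_0$ by $\sum_{e\in E}\nu_e=hD/2$. The scalar
p-integral is
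\begin{equation}\label{pinteq}
\Phi(\eps)=\frac{\Gamma(D/2)}{\prod_{e\in E}\Gamma(\nu_e)}
\int_\sigma\frac{\prod_e\alpha_e^{\nu_e}}{\Psi_G^{D/2}}\;\Omega_T ,
\end{equation}
where $\Omega_T$ is the standard invariant volume form of $T$. Indeed,
integrating out $\alpha_0$ gives the usual parametric representation.

The integral in \eqref{pinteq} is the period of some $I_G(x)$ on the line
$t_0=h\delta$, $t_e=0$ for $e\ne0$. The form $\lambda_\gamma$ vanishes on this
line only if $\gamma$ is a forest that does not contain the edge $0$. By
Proposition \ref{basicprop}(ii), such a forest can give a pole only if it is a
single edge $e$. In that case the Poincar\'e residue of $x$ vanishes, because
$\nu_e\ge1$. So $I_G(x)$ restricts to an element of $\cP((\eps))$.

On the same line, the prefactor in \eqref{pinteq} is a rational function of
$\eps$ times $\Gamma(1-\eps)^{-\ell}/N_G^*$. We define the motivic Laurent
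expansion of $\Gamma(1-\eps)^\ell\Phi(\eps)$ to be this rational function times
the restriction of $I_G(x)/N_G^*$.

\begin{proof}[Proof of Theorem \ref{mainthm}]
The first claim is now a special case of Theorem \ref{hatthm}. If a hatted
series has no pole, then neither do $f_0,f_3,f_5,f_6$, since they are its
coefficients of $1,\zeta_3,\zeta_5,\zeta_3^2$. At $\eps=0$ we have
$\hat\zeta_3=\zeta_3$ and $\hat\zeta_5=\zeta_5$.
\end{proof}

\begin{ex}
The one-loop bubble, multiplied by $\eps(1-2\eps)\Gamma(1-\eps)$, is
\[
\frac{\Gamma(1+\eps)\Gamma(1-\eps)^3}{\Gamma(1-2\eps)}
\equiv1-2\eps^3\hat\zeta_3-6\eps^5\hat\zeta_5+2\eps^6\hat\zeta_3^{\,2}
\pmod{F^7}.
\]
This is a unit in the ring of hatted series. So Theorem \ref{mainthm} also
holds in the $G$-scheme of \cite{BC1,BC3}, where each loop is normalized by
the bubble.
\end{ex}

\subsection{Convergent integrals}

\begin{proof}[Proof of Theorem \ref{periodthm}]
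Since $N_G$ has constant term $1$, Proposition \ref{basicprop}(iii) and
Theorem \ref{hatthm} put the generators of $\FP$ in $\cZ+F^7\cP$. This subspace
is a ring, which proves the first inclusion.

Both $\FP$ and $\cZ$ are stable under the de Rham Galois group. Hence
$(W_{13}\FP+\cZ)/\cZ$ is a union of de Rham realizations of objects of
$\mathcal H$. Each Hodge type $(p,q)$ that occurs has $p\ge7$ by the first
inclusion, and then $q\ge7$ by Hodge symmetry. As $p+q\le13$, the quotient is
zero.
\end{proof}

In particular the motivic form of \cite[Conjecture 1.2]{PS} holds, for all
graphs and all numerators. The dimensions $1,0,0,1,0,1,1$ predicted in
\cite[Table 1]{PS} for the weights $0,\dots,6$ are upper bounds at every loop
order. The numbers $\zeta(3)$, $\zeta(5)$ and $\zeta(3)^2$ all occur \cite{PS}.

\subsection{Higher weights}
The motivic coaction carries these constraints to all weights. Let
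$\mathfrak u$ be the Lie algebra of the unipotent radical of the de Rham Galois
group. It acts on $\cP$ by derivations.

\begin{cor}\label{coactcor}
Let $\xi$ be an element of $\FP$, or a finite value as in
Theorem \ref{mainthm}. Then $\partial_1\cdots\partial_k\xi\in\cZ+F^7\cP$ for
all $\partial_1,\dots,\partial_k\in\mathfrak u$. If $\xi$ is a linear
combination of motivic multiple zeta values, then its components of weight at
most seven are polynomials in $\zeta_3$, $\zeta_5$ and $\zeta_7$.
\end{cor}

\begin{proof}
The algebra $\FP$ is stable under $\mathfrak u$. An element
$\partial\in\mathfrak u$ acts $R$-linearly on $M_G$, and we have
$\partial I_G(x)=I_G(\partial x)$ and $\partial\log N_G^*\in R$. So $\partial$
preserves the $R$-module of all series $I_G(x)/N^*_G$. Therefore all iterated
derivatives of the series in Theorem \ref{mainthm} are hatted. Derivations do
not create poles, and the first claim follows.

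The multiple zeta values of weight seven are spanned by $\zeta_7$,
$\zeta_5\zeta_2$ and $\zeta_3\zeta_4$. The derivations dual to $\zeta_5$ and
$\zeta_3$ send the last two to $\zeta_2$ and $\zeta_4$, so these do not occur.
\end{proof}

For instance, no product $\zeta_{2j}\zeta_{2k+1}$ with $j\in\{1,2,3\}$ and
$k\ge1$ is a motivic Feynman period.

\subsection{The $\beta$-function}
Baikov and Chetyrkin deduced from the hatted representation that the
$\pi$-dependent terms of renormalization group functions are fixed by lower
orders \cite{BC2,BC3}. Their argument now applies at every order. We recall it
in the simplest case.

\begin{ex}
Let $J=g_0+O(g_0^2)$ be a power series with hatted coefficients, such as an
invariant charge of a massless theory in terms of its bare coupling $g_0$. Let
$g_0=g+\cdots$ be the unique substitution with purely polar higher coefficients
that makes $J$ finite. Define $\beta$ by
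$-\eps g_0\partial_{g_0}\log g=-\eps+\beta(g)$. Assume that
$\beta=\sum\beta_kg^k$ is independent of $\eps$, which is the motivic form of
renormalizability. Modulo $F^5$ we can write
$\beta=\beta^{(0)}+\zeta_3\beta^{(3)}+\zeta_4\beta^{(4)}$. Then for every $m$
\begin{equation}\label{betaeq}
\beta^{(4)}_m=\frac32\sum_{j+k=m}\frac{k-j}{k}\,\beta^{(0)}_j\beta^{(3)}_k .
\end{equation}

To see this, work modulo $F^5$. In the substitution, delete $\zeta_4$ and then
replace $\zeta_3$ by $\hat\zeta_3$. This defines a second coupling $\hat g$, and
$J$ is finite in $\hat g$ because its coefficients are hatted. Hence
$g=\hat g\,(1+\zeta_4f(\hat g))$ with $f$ regular at $\eps=0$. Comparing the two
flows gives
\[
\tfrac32\eps\beta^{(3)}+(\beta^{(0)}-\eps)\,g\partial_gf
=f\,g\partial_g\beta^{(0)}+\beta^{(4)} .
\]
Order by order in $g$, this yields $f_k=3\beta_k^{(3)}/2k$ and \eqref{betaeq}.
For $m=6,7$ one recovers \cite[(4.22), (4.28)]{BC3}.
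\end{ex}

\section{Summary and outlook}\label{summarypar}

\subsection{Results}
The graph coproduct gives the poles of an analytically regularized Feynman
integral. Through weight six the poles determine the motivic expansion, except
for the beta integrals that come from edges in series or in parallel. The
hatted representation and the no-$\pi$ theorem follow in this range at every
loop order, and so does the list of motivic Feynman periods of low weight.

\subsection{Scope}
The statements are about motivic lifts. Applying the period map gives
identities between real numbers. To conclude, for example, that the real number
$\zeta(2)$ is not a Feynman period, one would need injectivity of the period
map, which is open.

Some bound on the weight is necessary. In weight eight, convergent integrals
contain $\zeta(5,3)-\frac{29}{12}\zeta(8)$, so the last assertion of
Corollary \ref{coactcor} cannot be expected to extend. In weight twelve,
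$\pi^{12}$ itself occurs \cite{BC3,Por}.

\subsection{Outlook}
We have not proved the hatted representation in weights seven to eleven, where
\cite{BC3} proposes explicit hatted constants. Theorem \ref{smallthm} confines
the new constants of each weight to finitely many graphs, and the method of
\S\ref{rigidpar} should shorten that list considerably. New input is first
needed in weight seven. There \eqref{keyeq} acquires the quadratic solution
$b=v_4^2$, $b_{ij}=v_jv_4$, where $v_j$ is the sum of the $s_e$ over the edges
at the vertex $j$.

\appendix
\section{Hodge theory glossary}

Varieties are complex. The references are \cite{BBD,Sa} for sheaves and
\cite{OT} for hyperplane arrangements.

\medskip\noindent\textbf{(A1) Strictness.}
The functor $F^p$ is exact on mixed Hodge structures. Inverse limits of finite
dimensional spaces are exact, so the same holds for cohomology with
coefficients in $\cL$ or $\cL'$.

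\medskip\noindent\textbf{(A2) Bounds.}
If the stalks of a constructible Hodge sheaf $\mathcal F$ on $Z$ satisfy
$F^{m+1}=0$, then $F^{j+m+1}H^j_c(Z,\mathcal F)=0$. If $\dim Z\le d$, then
$F^{d+1}H_c^j(Z)=0$. Consequently $F^dH^j_c(Z)$ does not change when a closed
subset of dimension less than $d$ is removed. It is the sum of the groups
$H^{j-d}(Y,\Omega_Y^d)$, where $Y$ runs over smooth projective models of the
$d$-dimensional components of $Z$.

\medskip\noindent\textbf{(A3) Arrangements.}
The cohomology ring of a hyperplane arrangement complement is generated by the
logarithmic differentials of ratios of the defining linear forms. So in
dimension $d$ the group $H^j_c$ has type $(j-d,j-d)$. The same holds for
products of such complements. If all non-empty fibers of a morphism $Z\to Z'$
are such products, of dimension at least $d$, then the Leray spectral sequence
and (A2) show that $Z$ has defect at least $d$.

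\medskip\noindent\textbf{(A4) Minimal complexes.}
The groups $H^*(Z,\cL)$ are computed by a finite complex of free $R$-modules
with terms $H^j(Z)\otimes R$. Its reduction modulo $\mathfrak m^k$ computes
$H^*(Z,\cL_k)$. The same holds with compact supports and for $\cL'$. If $Z$ is
smooth of dimension $d$, the complexes for $H^*(Z,\cL)$ and
$H_c^{2d-*}(Z,\cL')(d)$ are dual over $R$.

\end{document}
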